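# Maximum of the characteristic polynomial and optimal rigidity for the free sum of matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=A+UBU^*$, where $A$ and $B$ are deterministic real diagonal $N\times N$ matrices and $U$ is Haar distributed on the orthogonal ($\beta=1$) or unitary ($\beta=2$) group. We show that the maximum of the centered logarithm of the characteristic polynomial over an interval in the regular bulk is $\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$ plus a tight error, as the Fyodorov–Hiary–Keating conjecture predicts. The same holds for $\pm\pi$ times the centered eigenvalue counting function. This determines the largest displacement of a bulk eigenvalue up to $O(1/N)$. The GOE and the GUE are covered as corollaries. The proof has two steps: (1) an interpolation in the spectral scale replaces the fluctuations, finest first, by a Gaussian field; (2) its error is controlled by Ward identities and by a local law, free of logarithmic losses, at an energy sampled from the Gibbs measure of the field.

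## 1. Introduction

Voiculescu [28] discovered that two large Hermitian matrices become free when one of them is rotated at random. The eigenvalue distribution of the *free sum* $H=A+UBU^*$ is therefore close to the free additive convolution $\mu=\mu_A\boxplus\mu_B$ of the eigenvalue distributions of $A$ and $B$.

The deviations from $\mu$ have been studied one scale at a time. On the global scale they are Gaussian [14, 27]. Bao, Erdős and Schnelli [4, 5] proved local laws, which locate the bulk eigenvalues up to $N^{-1+\epsilon}$. Che and Landon [11] proved universality on the scale $1/N$. For the scales in between, Bao, Schnelli and Xu [6] showed that $\operatorname{Tr}f((H-E)/\eta)$ is asymptotically Gaussian when $N^{-1}\ll\eta\ll1$, with the scale invariant variance $\frac1{\beta\pi}\int|\xi||\hat f(\xi)|^2d\xi$.

This variance suggests that the logarithm of the characteristic polynomial and the counting function are log-correlated fields, to which about $\log N$ scales contribute equally. Their extremes are created by atypical behaviour on all these scales at once, so a central limit theorem cannot detect them. Our main result identifies the extremes up to a bounded error. For an interval $I$ in the regular bulk,

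$$\sup_{x\in I}\Big(\log|\det(H-x)|-N\!\int\log|t-x|\,d\mu(t)\Big)=\sqrt{\tfrac2\beta}\Big(\log N-\tfrac34\log\log N\Big)+O_{\mathbb P}(1).\tag{1.1}$$

The same expansion gives the largest displacement of a bulk eigenvalue. We also obtain Gaussian fluctuations of single eigenvalues, first found for the GUE in [19]. That result is among the applications of mesoscopic limit theorems [23] cited as motivation in [6].

The expansion (1.1) was predicted by Fyodorov, Hiary and Keating [16] for the circular unitary ensemble and by Fyodorov and Simm [17] for the GUE. For circular ensembles, the first term, the second term, tightness and convergence in law were proved in [1], [25], [12] and [26] respectively. Less is known for Hermitian matrices. The first term was found in [22, 13] for unitarily invariant ensembles. Bourgade, Lopatto and Zeitouni [9] found it for Wigner matrices and $\beta$-ensembles, and compared Gaussian divisible matrices with the Gaussian ensembles up to tightness. Augeri and Zeitouni [2] obtained the second term for random Jacobi matrices, including the Gaussian $\beta$-ensembles. We know of no earlier proof of the first term for the free sum, or of tightness for the GOE or the GUE.

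Our proof has three ingredients. The first is Kahane's interpolation formula [21], which we apply in the spectral scale. The second is the system of Ward identities for the Haar measure, linearized by analytic subordination. We take this from [6], together with the form of the two-point kernel. The third is a local law under tilted measures. Loop equations under a tilt go back to Johansson [20] and are central in [9], and they were used in [10] to prove local laws without logarithmic losses. For their recent use on the microscopic scale see [8, 18]. The new points here are the interpolation in the scale and a way of closing the local law when the tilt depends on the whole field. On the Gaussian side we use the freezing theorem of Madaule, Rhodes and Vargas [24].

Section 2 contains the model, the results and an outline of the proof. Section 3 collects preliminaries. In Section 4 we prove the main theorem, assuming an approximate integration by parts formula. The tilted local law is proved in Section 5 and that formula in Section 6. The corollaries are proved in Section 7.

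We use the following notation. The normalized trace is $\tau=N^{-1}\operatorname{Tr}$. We write $\|T\|_p=\tau(|T|^p)^{1/p}$, and $\|T\|=\|T\|_\infty$ is the operator norm. The relations $a\lesssim b$ and $a=O(b)$ mean $|a|\le Cb$ with $C$ independent of $N$, and $a\asymp b$ means $a\lesssim b\lesssim a$. A tight sequence of random variables is denoted by $O_{\mathbb P}(1)$. Throughout, $N$ is sufficiently large.

## 2. Main results

### 2.1. Setup

Let $A,B$ be deterministic real diagonal $N\times N$ matrices with empirical spectral measures $\mu_A,\mu_B$. Let $U$ be Haar distributed on $O(N)$ if $\beta=1$ and on $U(N)$ if $\beta=2$. The eigenvalues of $H=A+UBU^*$ are $\lambda_1\le\dots\le\lambda_N$.

**Assumption 2.1.** We have $\|A\|,\|B\|\le M_0$ for a constant $M_0$. The measures $\mu_A,\mu_B$ converge weakly to $\mu_1^\infty,\mu_2^\infty$. Neither limit is a point mass, and at least one is supported on more than two points.

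Write $m_\nu(z)=\int(t-z)^{-1}d\nu(t)$, and put $\mu=\mu_A\boxplus\mu_B$ and $m=m_\mu$. There are analytic *subordination functions* $\omega_1,\omega_2:\mathbb C^+\to\mathbb C^+$ with $\operatorname{Im}\omega_j(z)\ge\operatorname{Im}z$ and

$$m(z)=m_{\mu_A}(\omega_1(z))=m_{\mu_B}(\omega_2(z)),\qquad \omega_1(z)+\omega_2(z)-z=-\frac1{m(z)};\tag{2.1}$$

see [7]. We extend them to the lower half-plane by conjugation.

The *regular bulk* $\mathcal B$ is the set of real points at which the Stieltjes transform of $\mu_1^\infty\boxplus\mu_2^\infty$ has a finite boundary value with positive imaginary part. It is open and nonempty [3]. On compact subsets of $\mathcal B$, the measure $\mu$ has a density $\rho$.

With the principal branch of the logarithm, define

$$X(z)=\sum_{i}\log(\lambda_i-z)-N\int\log(t-z)\,d\mu(t),\qquad z\in\mathbb C\setminus\mathbb R .$$

The boundary values of $\operatorname{Re}X$ and $\operatorname{Re}(\pm iX)$ from above are

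$$X_0(x)=\log|\det(H-x)|-N\!\int\log|t-x|\,d\mu(t),\qquad X_\pm(x)=\pm\pi\big(\#\{i:\lambda_i\le x\}-N\mu((-\infty,x])\big).$$

### 2.2. Main results

Fix $c_1,c_2\in\mathbb C$. For $0<\eta\le s$ let

$$\ell_s(x)=\operatorname{Re}\big[c_1X(x+is)+c_2X(x+is+i\eta)\big].$$

Let $Y_s$ be a centered Gaussian field, independent of $H$, with covariance

$$\Gamma_s(x,x')=\frac1\beta\int_0^\infty|c_1+c_2e^{-\eta\xi}|^2\,\big(e^{-2\eta\xi}-e^{-2s\xi}\big)\cos(\xi(x-x'))\,\frac{d\xi}\xi .\tag{2.2}$$

Note that $Y_\eta=0$. Put $g(Z)=Z/(1+Z)$ and $\operatorname{logit}p=\log\frac p{1-p}$. For a finite nonzero measure $\varpi$ define

$$\Pi_s=\mathbb E\,g\Big(\int e^{\ell_s(x)+Y_s(x)}\,\varpi(dx)\Big).$$

**Proposition 2.2** (Gaussian comparison). *Under Assumption 2.1, each point of $\mathcal B$ has a compact neighbourhood $I$ and a number $s_0>0$ with the following property. For all $c_1,c_2$ there are $K_0$ and $C$ such that*

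$$|\operatorname{logit}\Pi_\eta-\operatorname{logit}\Pi_s|\le C\big((N\eta)^{-1/2}+s\big)$$

*for all $K_0/N\le\eta\le s\le s_0$ and all finite nonzero measures $\varpi$ on $I$.*

The estimate is uniform in $\varpi$ and holds down to a constant multiple of the eigenvalue spacing. Set

$$b_N=\sqrt{2/\beta}\,\big(\log N-\tfrac34\log\log N\big).$$

**Theorem 2.3.** *Under Assumption 2.1, let $I\subset\mathcal B$ be a compact interval with nonempty interior. Then*

$$\sup_{x\in I}X_\bullet(x)=b_N+O_{\mathbb P}(1)\qquad\text{for each }\bullet\in\{0,+,-\}.$$

Define the classical locations $\hat\lambda_k\in I$ by $\mu((-\infty,\hat\lambda_k])=k/N$, and put $d_k=\pi N\rho(\hat\lambda_k)(\lambda_k-\hat\lambda_k)$.

**Corollary 2.4** (Optimal rigidity and single eigenvalues). *Under the same assumptions, for both signs,*

$$\max_{k:\ \hat\lambda_k\in I}(\pm d_k)=b_N+O_{\mathbb P}(1).$$

*For any $k=k_N$ with $\hat\lambda_k\in I$, the variable $d_k/\sqrt{\beta^{-1}\log N}$ converges in law to a standard Gaussian.*

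**Corollary 2.5.** *Theorem 2.3 and Corollary 2.4 hold for the GOE and the GUE, with $\mu$ the semicircle law on $[-2,2]$ and $I\subset(-2,2)$.*

**Remark 2.6.** We do not need the condition $m'\ne0$ imposed in [6]. We do not prove that the $O_{\mathbb P}(1)$ terms converge in law, which is also part of the conjecture in [16, 17]. Nor do we treat the spectral edges.

### 2.3. Outline of proof

As $s$ grows, $\ell_s$ loses its finest fluctuations and $Y_s$ gains them. If $X$ were the Gaussian field suggested by [6], then $\Pi_s$ would be constant. To show that it is nearly constant, we need an approximate Gaussian integration by parts formula for $X'(x+is)$ against functions of $\ell_s$. This is Proposition 4.1. It involves only the scale $s$, and its error $s^{-1}(Ns)^{-1/2}+1$ has a bounded integral over $K_0/N\le s\le s_0$.

In this formula the energy $x$ is drawn from the Gibbs measure proportional to $e^{\ell_s}d\varpi$, so it is typically an exceptional point of the field. Moreover, the law of $H$ is tilted by a weight that depends on $\ell_s$ at all energies. The Ward identities bound the probability that the local law fails at $x$ in terms of the eigenvalue density near an independent Gibbs sample $x'$. Since $x$ and $x'$ have the same law, this estimate closes; see Proposition 5.2.

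The freezing theorem then gives $\int_Ie^{\ell_\eta}dx$ up to a bounded factor, for $\eta$ of order $1/N$ and $|c_1+c_2|$ large. Deterministic inequalities convert this into Theorem 2.3.

## 3. Preliminaries

Let $V$ be an independent copy of $U$, and put $a_1=VAV^*$ and $a_2=UBU^*$. The spectrum of $a_1+a_2$ has the same law as that of $H$, so from now on $H=a_1+a_2$. We write $G=G(z)=(H-z)^{-1}$ and $m_N=\tau(G)$. Thus $X'=-N(m_N-m)$.

### 3.1. Properties of the subordination functions

Let $R_j(z)=(a_j-\omega_j(z))^{-1}$ and $L_j(z,\zeta)=\tau(R_j(z)R_j(\zeta))$. The $L_j$ are deterministic. From (2.1),

$$\omega_j'(z)L_j(z,z)=m'(z),\qquad\omega_1'+\omega_2'=1+\frac{m'}{m^2},\qquad(\omega_j(z)-\omega_j(\zeta))L_j(z,\zeta)=m(z)-m(\zeta).\tag{3.1}$$

The linear map

$$(y_1,y_2)\mapsto\big(m(z)m(\zeta)(y_1+y_2)-L_j(z,\zeta)\,y_j\big)_{j=1,2}\tag{3.2}$$

has determinant $-m(z)^2m(\zeta)^2\Delta(z,\zeta)$, where

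$$\Delta(z,\zeta)=1-\prod_{j=1,2}\Big(\frac{L_j(z,\zeta)}{m(z)m(\zeta)}-1\Big).$$

**Lemma 3.1.** *Let $I\subset\mathcal B$ be a compact interval. Uniformly in $z=x+it$ with $x\in I$ and $t>0$, and with $r=1+t$,*

$$\operatorname{Im}\omega_j\asymp r,\qquad|\omega_j-z|+|\omega_j'|\lesssim1,\qquad\operatorname{Im}m\asymp|m|\asymp r^{-1},\qquad|\Delta(z,z)|\gtrsim1 .$$

*For bounded $t$, the $\omega_j$ converge uniformly to the subordination functions of $\mu_1^\infty,\mu_2^\infty$.*

For bounded $t$ this is the stability theorem of [3, Theorems 2.5 and 2.7, Section 5]; see also [6, Section 3.1]. For large $t$ it follows from (2.1) and the expansion $-1/m_\nu(\omega)=\omega+O(1)$ for compactly supported $\nu$.

In particular $\omega_j$, $m$ and $\rho$ are uniformly Lipschitz, and $\rho\asymp1$ on $I$. Hence each point of $\mathcal B$ has a neighbourhood $I$ of length at most $1$ and a number $s_0\le1$ such that

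$$|\Delta(z,\zeta)|\gtrsim1\qquad\text{for }z,\zeta\in I+i(0,2s_0].\tag{3.3}$$

We fix such $I$ and $s_0$. Implicit constants may depend on them and on $c_1,c_2$, but never on $\eta$, $s$ or $\varpi$ unless we say so.

### 3.2. Ward identities

Fix $j\in\{1,2\}$. For $\Xi$ in the Lie algebra of the group, let $\partial_\Xi$ be the derivative at $\epsilon=0$ along $a_j\mapsto e^{\epsilon\Xi}a_je^{-\epsilon\Xi}$, the other summand being fixed. We extend it complex linearly in $\Xi$. Then

$$\partial_\Xi f(a_j)=[\Xi,f(a_j)],\qquad\partial_\Xi G=-G[\Xi,a_j]G .$$

For a smooth scalar function $F$ of $(a_1,a_2)$, define the matrix $\nabla_jF$ by $\partial_\Xi F=\operatorname{Tr}(\Xi\nabla_jF)$. It is taken antisymmetric if $\beta=1$. Our scalar functions are invariant under simultaneous conjugation of $a_1$ and $a_2$, so $\nabla_1F=-\nabla_2F$, and we omit the index inside norms. For example,

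$$\nabla_jX(z)=[a_j,G(z)],\qquad\nabla_j\,\tau(f(a_i)G)=-N^{-1}[a_j,Gf(a_i)G]\quad(i\neq j).\tag{3.4}$$

Put $\vartheta=2/\beta-1\in\{0,1\}$.

**Lemma 3.2.** *Let $w$ be a product of resolvents and of functions of $a_1$ or $a_2$, and write $\partial_\Xi w=\sum_lP_l\,\Xi\,P_l'$. Then*

$$\mathbb E\Big[F\sum_l\tau(P_l)\tau(P_l')\Big]=-\frac2{\beta N}\,\mathbb E\,\tau(\nabla_jF\,w)+\frac\vartheta N\,\mathbb E\Big[F\sum_l\tau\big(P_l(P_l')^T\big)\Big].\tag{3.5}$$

*Proof.* Invariance of the Haar measure gives $\mathbb E\,\partial_\Xi(Fw_{pq})=0$. Take $\Xi=E_{pq}-\vartheta E_{qp}$, where $E_{pq}$ are the matrix units. Sum over $p,q$ and divide by $N^2$. ∎

### 3.3. Gaussian fields

Let $\psi(Z)=Z/(1+Z)^2=g(Z)(1-g(Z))$. By Jensen's inequality,

$$\mathbb E\psi(Z)\le\mathbb Eg(Z)\,\big(1-\mathbb Eg(Z)\big).\tag{3.6}$$

Let $Y_u$ be continuous centered Gaussian fields whose covariances $\Gamma_u$ are continuously differentiable in $u$, and let $Z=\int e^{Y_u}d\varpi$. Gaussian integration by parts gives Kahane's formula [21]

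$$\frac d{du}\mathbb Eg(Z)=\frac12\,\mathbb E\Big[\psi(Z)\big\langle\dot\Gamma_u(x,x)-2g(Z)\dot\Gamma_u(x,x')\big\rangle\Big].\tag{3.7}$$

Here $\langle\cdot\rangle$ averages over independent $x,x'$ with law $Z^{-1}e^{Y_u}d\varpi$.

Let $k\geq0$ be a smooth, even, compactly supported, positive definite function with $k(0)=1$. Let $\mathcal X_T$ be the centered Gaussian field on $\mathbb R$ with covariance $\int_1^{e^T}k(u(x-x'))\,du/u$. For $|x-x'|\le1$ this covariance is $-\log(|x-x'|+e^{-T})+O(1)$.

**Theorem 3.3** ([24, Theorem 2.2], [15]). *For $\kappa>\sqrt2$, the random measures*

$$e^T\exp\Big(\kappa\Big[\mathcal X_T(x)-\sqrt2\,\big(T-\tfrac34\log T\big)\Big]\Big)\,dx$$

*converge in law as $T\to\infty$. The limit almost surely gives finite positive mass to every bounded nondegenerate interval.*

## 4. Proof of Proposition 2.2 and Theorem 2.3

### 4.1. Interpolation in the scale

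Fix $\eta\le s\le s_0$ and a deterministic finite nonzero measure $\varpi$ on $I$. Let $Z=\int e^{\ell_s}d\varpi$, and let $\langle\cdot\rangle$ average over independent $x,x'$ with law $Z^{-1}e^{\ell_s}d\varpi$. Define a probability measure on the triples $(H,x,x')$ by

$$\mathbf E[\,\cdot\,]=\frac{\mathbb E[\psi(Z)\langle\,\cdot\,\rangle]}{\mathbb E\,\psi(Z)} .\tag{4.1}$$

It is symmetric in $x$ and $x'$. Put $z_1=x+is$ and $z_2=x+is+i\eta$, and define $z_1',z_2'$ in the same way from $x'$. The next two statements are proved in Sections 6 and 5 respectively.

**Proposition 4.1.** *There is $K_0$ such that, if $Ns\ge K_0$ and $z\in\{z_1,z_2\}$,*

$$\mathbf E\big[N(m_N-m)(z)\big]=\frac1\beta\sum_{l=1,2}\bar c_l\,\mathbf E\Big[\frac1{z-\bar z_l}-\frac{2g(Z)}{z-\bar z_l'}\Big]+O\Big(\frac1{s\sqrt{Ns}}+1\Big).$$

**Lemma 4.2.** *For each fixed $s\in(0,s_0]$, we have $\mathbb E\sup_{x\in I}|X(x+it)|\le C_s$ for $t\in[s,2s]$.*

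*Proof of Proposition 2.2.* Differentiate (2.2) and use $\int_0^\infty e^{i\xi w}d\xi=i/w$ for $\operatorname{Im}w>0$. This gives

$$\dot\Gamma_s(x,x')=\frac2\beta\operatorname{Re}\sum_{k,l}\frac{i\,c_k\bar c_l}{z_k-\bar z_l'} .$$

We also have $\partial_s\ell_s(x)=-\operatorname{Re}\sum_ki\,c_kN(m_N-m)(z_k)$. Proposition 4.1 therefore says that

$$\mathbb E\Big[\psi(Z)\Big\langle\partial_s\ell_s(x)+\tfrac12\dot\Gamma_s(x,x)-g(Z)\dot\Gamma_s(x,x')\Big\rangle\Big]=O\Big(\frac1{s\sqrt{Ns}}+1\Big)\,\mathbb E\psi(Z).$$

Apply this conditionally on $Y_s$, with $\varpi$ replaced by $e^{Y_s}\varpi$, and average over $Y_s$. By (3.7), the left side becomes $\frac d{ds}\Pi_s$. By (3.6), the averaged $\mathbb E\psi(Z)$ is at most $\Pi_s(1-\Pi_s)$. Hence

$$\Big|\frac d{ds}\operatorname{logit}\Pi_s\Big|\lesssim\frac1{s\sqrt{Ns}}+1 .$$

Integrating from $\eta$ to $s$ proves the proposition. ∎

### 4.2. The free energy

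**Proposition 4.3.** *Let $\gamma=|c_1+c_2|>\sqrt{2\beta}$, and let $\eta=K/N$ with $K\ge K_0$ fixed. Then*

$$\log\Big(N\int_Ie^{\ell_\eta(x)}dx\Big)=\gamma b_N+O_{\mathbb P}(1).$$

*Proof.* For positive random variables $Z_N$, the sequence $\log Z_N$ is tight if and only if $\operatorname{logit}\mathbb Eg(e^{-y}Z_N)\to\mp\infty$ as $y\to\pm\infty$, uniformly in large $N$. This criterion is unaffected by bounded changes of the logit. We use it with $\varpi=Ne^{-\gamma b_N}dx$ on $I$.

Put $T=\log(1/\eta)$ and $\kappa=\gamma/\sqrt\beta>\sqrt2$. Then $\kappa\sqrt2\,(T-\frac34\log T)=\gamma b_N+O(1)$. By Theorem 3.3, $\log\int e^{\kappa\mathcal X_T}d\varpi$ is tight.

In (2.2) we have $|c_1+c_2e^{-\eta\xi}|^2=\gamma^2+O(\eta\xi)$. Hence

$$\Gamma_{s_0}(x,x')=\frac{\kappa^2}2\log\frac{(x-x')^2+4s_0^2}{(x-x')^2+4\eta^2}+O(1).$$

So $Y_{s_0}$ and $\kappa\mathcal X_T$ have covariances that differ by $O(1)$ on $I\times I$. Interpolate linearly between the two covariances. By (3.7) and (3.6), the logit changes by $O(1)$, uniformly in $y$. Thus $\log\int e^{Y_{s_0}}d\varpi$ is tight.

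By Lemma 4.2, $\log\int e^{\ell_{s_0}+Y_{s_0}}d\varpi$ is tight as well. Proposition 2.2, applied to $e^{-y}\varpi$ with $s=s_0$, completes the proof. ∎

### 4.3. Proof of Theorem 2.3

Let $I'$ be a compact nondegenerate interval in the interior of $I$. We first bound the three fields from above by smoothed ones, in the spirit of Beurling–Selberg majorants.

**Lemma 4.4.** *For each $\bullet\in\{0,+,-\}$ there are absolute constants $c_1,c_2$ with $|c_1+c_2|=1$ and the following property. For small $\eta$, each $x\in I'$ lies in an interval $I_x\subset I$ of length $\eta$ such that*

$$X_\bullet(x)\le\frac1\eta\int_{I_x}\ell_\eta(y)\,dy+O(N\eta).$$

*For $\bullet=\pm$ we also have $X_\pm(x)\le\ell_\eta(x)+O(N\eta)$ for all $x\in I$.*

*Proof.* Consider first $\bullet=0$. The function $\phi(u)=\log(u^2+\eta^2)$ satisfies $|\phi''(u+v)|\le4/(u^2+\eta^2)$ for $|v|\le\eta/2$. So the average of $\phi(u+v)$ over these $v$ is at least

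$$\phi(u)-\frac{\eta^2}{6(u^2+\eta^2)}\ \ge\ \log u^2 .$$

Sum this over $u=\lambda_i-x$. The centerings differ by $O(N\eta)$ because $m$ is bounded. This gives the claim with $c_1=1$, $c_2=0$ and $I_x$ centered at $x$.

For $\bullet=\pm$, note that $2\arg(y-i)-\arg(y-2i)=-\pi\mathbf 1_{y\le0}+O(|y|^{-3})$ as $|y|\to\infty$. Hence there is an absolute constant $C_1$ such that

$$\big|\pi\mathbf 1_{y\le0}+2\arg(y-i)-\arg(y-2i)\big|\le C_1\log\Big|\frac{y-2i}{y-i}\Big|,\qquad y\in\mathbb R .$$

Sum this over $y=(\lambda_i-x)/\eta$. The right side is $O((1+y^2)^{-1})$. Therefore, with $y=(t-x)/\eta$, both sides have integral $O(N\eta\operatorname{Im}m(x+i\eta))=O(N\eta)$ against $N\mu(dt)$. We obtain $X_\pm(x)\le\ell_\eta(x)+O(N\eta)$ with $c_1=\pm2i-C_1$ and $c_2=\mp i+C_1$.

Finally, the counting function is nondecreasing, so $X_\pm(x)\le X_\pm(x\pm v)+O(N\eta)$ for $0\le v\le\eta$. Averaging over $v$ finishes the proof. ∎

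Fix $\gamma>\sqrt{2\beta}$. Take $\eta=K/N$, with $K$ fixed and large enough for the finitely many applications of Proposition 4.3 below.

*Upper bound.* By Lemma 4.4 and Jensen's inequality,

$$\sup_{I'}e^{\gamma X_\bullet}\le C_K\,N\int_Ie^{\gamma\ell_\eta}dx .$$

Proposition 4.3, with coefficients $\gamma c_1,\gamma c_2$, gives $\sup_{I'}X_\bullet\le b_N+O_{\mathbb P}(1)$.

*Lower bound.* Let $\ell(x)=\operatorname{Re}[cX(x+i\eta)]$, with $c=1$ for $\bullet=0$ and $c=\pm i$ for $\bullet=\pm$. Apply Proposition 4.3 on $I'$ to $\gamma\ell$ and to $2\gamma\ell$. Since

$$\int_{I'}e^{2\gamma\ell}dx\le e^{\gamma\sup_{I'}\ell}\int_{I'}e^{\gamma\ell}dx,$$

we get $\sup_{I'}\ell\ge b_N+O_{\mathbb P}(1)$. Moreover, $\ell$ is the Poisson integral of $X_\bullet$:

$$\ell(x)=\frac1\pi\int\frac{\eta}{(t-x)^2+\eta^2}\,X_\bullet(t)\,dt .$$

For $x\in I'$, the region $t\notin I$ contributes $O(N\eta)$. Indeed, the integral of $(1+|\log|t-\lambda||)/(t-x)^2$ over this region is bounded uniformly in $|\lambda|\le2M_0$. Therefore $\sup_{I'}\ell\le\max(\sup_IX_\bullet,0)+O(K)$, and so $\sup_IX_\bullet\ge b_N+O_{\mathbb P}(1)$.

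A general compact interval in $\mathcal B$ with nonempty interior is covered by finitely many intervals of type $I'$, and it contains one of type $I$. This proves Theorem 2.3. ∎

## 5. Local law under the tilted measure

### 5.1. Stability

Let $\mathcal H$ be the Sobolev space $H^1([-M_0,M_0])$. Let $(e_n)_{n\ge0}$ be its orthonormal basis of Neumann cosines, so that $\sum_n\|e_n\|_\infty^2<\infty$. For $z=x+it$ with $x\in I$ and $t>0$, and for $f\in\mathcal H$, define

$$u_j(f)=\tau\big(f(a_j)(a_j-\omega_j)G\big)-\tau(f(a_j)),\qquad\Lambda(z)^2=\sum_{j,n}|u_j(e_n)|^2 .$$

Thus $|u_j(f)|\le\|f\|_{\mathcal H}\Lambda$. Put $r=1+t$ and $\alpha_j(y)=r/(y-\omega_j)$. By Lemma 3.1, multiplication by $\alpha_j$ is bounded on $\mathcal H$, uniformly in $z$. We have

$$\tau(f(a_j)G)-\tau(f(a_j)R_j)=r^{-1}u_j(f\alpha_j)=O(r^{-1}\|f\|_{\mathcal H}\Lambda).\tag{5.1}$$

In particular $m_N-m=r^{-1}u_j(\alpha_j)$. Also, by (2.1),

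$$u_1(1)+u_2(1)=\frac{m_N-m}m .\tag{5.2}$$

For $w=fG$, with $f=f(a_j)$, we have

$$\partial_\Xi w=\Xi fG-f\Xi G-fG\,\Xi\,a_jG+fGa_j\,\Xi\,G .$$

The sum on the left of (3.5) then equals

$$Q_j(f):=m_N\,u_j(f)-\tau(f(a_j)G)\,u_j(1),$$

and (3.5) reads

$$\mathbb E[F\,Q_j(f)]=-\frac2{\beta N}\mathbb E\,\tau\big(\nabla_jF\,f(a_j)G\big)+\frac\vartheta N\mathbb E\big[F\,\tau([a_j,G]f(a_j)G)\big].\tag{5.3}$$

By (5.1),

$$rQ_j(f)=S_j(f)+O(\|f\|_{\mathcal H}\Lambda^2),\qquad S_j(f):=rm\,u_j(f)-\tau\big((f\alpha_j)(a_j)\big)\,u_j(1).\tag{5.4}$$

**Lemma 5.1.** *We have $\sum_{j,n}|S_j(e_n)|^2\asymp\Lambda^2$. There is $\varepsilon_0\in(0,\frac12)$ such that, for all $t>0$,*

$$\Lambda\le2\varepsilon_0\quad\Longrightarrow\quad\Lambda^2\lesssim\operatorname{Re}\sum_{j,n}\overline{S_j(e_n)}\;rQ_j(e_n).\tag{5.5}$$

*Proof.* The upper bound on the sum is clear. By (5.2),

$$S_j(\alpha_j)=r^2\big[m^2(u_1(1)+u_2(1))-L_j(z,z)u_j(1)\big].$$

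This is $r^2$ times the map (3.2), and by Lemma 3.1 it has a uniformly bounded inverse. So $u_1(1)$ and $u_2(1)$ are bounded by the norms of the functionals $S_1,S_2$. Since $|rm|\asymp1$, the definition of $S_j$ gives the same bound for the functionals $u_j$. Finally, by (5.4), the sum in (5.5) is $\sum|S_j(e_n)|^2+O(\Lambda^3)$. ∎

Since $u_1(f)=\tau(f(a_1)(z-\omega_1-a_2)G)$, and similarly for $u_2$, we have $\Lambda\lesssim1/t$ deterministically. Fix $t_0\ge2$ such that $\Lambda<\varepsilon_0/2$ for all $t\ge t_0$.

Let $\chi(z)\in[0,1]$ be a fixed smooth function of $\Lambda(z)^2$ that equals $1$ if $\Lambda\le\varepsilon_0$ and $0$ if $\Lambda\ge2\varepsilon_0$. Suppose that $t\le t_0$ and $\Lambda\le2\varepsilon_0$. Then $|m_N|\lesssim1$, so $\|G\|_2^2=t^{-1}\operatorname{Im}m_N\lesssim t^{-1}$. Using $\|G\|\le t^{-1}$ and (3.4), we get for $2\le p\le\infty$

$$\|G\|_p\lesssim t^{\frac1p-1},\qquad\|\nabla u_j(f)\|_p\lesssim\frac{\|f\|_\infty}Nt^{\frac1p-2},\qquad\|\nabla\chi\|_p\lesssim\frac1Nt^{\frac1p-2},\qquad|\partial_t\Lambda|\lesssim\frac1t .\tag{5.6}$$

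The second bound also holds for $\overline{u_j(f)}$.

### 5.2. The local law

We return to the setting of (4.1), and write $K=Ns$. Define

$$M(x)=1+\sup_{t\ge s}|m_N(x+it)|,\qquad\Omega(x)=\Big\{\sup_{t\ge s}\Lambda(x+it)\ge\varepsilon_0\Big\}.$$

Outside the bad event $\Omega(x)$, we have $M(x)\lesssim1$ and $\chi(x+it)=1$ for all $t\ge s$.

**Proposition 5.2.** *There is $K_0$ such that, for $K\ge K_0$ and $s\le t\le t_0$,*

$$\mathbf E\,M(x)\lesssim1,\qquad\mathbf E\big[\mathbf 1_{\Omega(x)}M(x)\big]\lesssim K^{-3/2},\qquad\mathbf E\big[(\chi\Lambda)(x+it)^2\big]\lesssim K^{-2}.$$

*Proof.* **Step 1: the gradient of the weight.** Under $\mathbf E$, the pair $(H,x)$ has a density proportional to

$$W_x=e^{\ell_s(x)}(1+Z)^{-2}$$

with respect to $\mathbb P\otimes\varpi$. By (3.4),

$$\nabla_j\log W_x=\nabla_j\ell_s(x)-2g(Z)\langle\nabla_j\ell_s\rangle,\qquad\nabla_j\ell_s(x)=\frac12\sum_l\big[a_j,\,c_lG(z_l)+\bar c_lG(\bar z_l)\big].\tag{5.7}$$

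For $y\in I$ and $t\ge s$, the interval $[y-t,y+t]$ contains at most $2NtM(y)$ eigenvalues. Summing over dyadic $t$ gives $\|G(y+is)\|_q^q\lesssim M(y)s^{1-q}$ for $q\in\{\frac32,2\}$. The same bound holds at $y+is+i\eta$. Put $\bar M=M(x)+\langle M\rangle$. By Jensen's inequality,

$$\|\nabla\log W_x\|_q\lesssim\bar M^{1/q}s^{1/q-1}.\tag{5.8}$$

**Step 2: one spectral parameter.** Fix $x\in I$ and $z=x+it$ with $s\le t\le t_0$. Apply (5.3) with $f=e_n$ and $F=W_x\chi^2\overline{S_j(e_n)}$, and sum over $j,n$. By (5.5), the real part of the left side is $\gtrsim\mathbb E[W_x\chi^2\Lambda^2]$.

There are three contributions to the right side. In each of them, the sum over $n$ is controlled by the Cauchy–Schwarz inequality and $\sum_n\|e_n\|_\infty^2<\infty$.

- When $\nabla_j$ acts on $\chi^2\overline{S_j(e_n)}$, (5.6) with $p=2$ gives $\mathbb E[W_x]\,(Nt)^{-2}$.
- The term with $\vartheta$ is $\lesssim\mathbb E[W_x\chi^2\Lambda]\,(Nt)^{-1}$.
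- When $\nabla_j$ acts on $W_x$, Hölder's inequality, (5.8) and (5.6) with $1/p=1-1/q$ give $\mathbb E[W_x\chi^2\Lambda\,\Theta_q]$, where

$$\Theta_q=K^{-1}(\bar Ms/t)^{1/q}.$$

Since $\chi\Lambda\le1$, for every $\epsilon>0$ we have $\chi^2\Lambda\Theta_q\le\epsilon\chi^2\Lambda^2+C_\epsilon\min(\Theta_q,\Theta_q^2)$. The term with $\vartheta$ is treated in the same way. Absorb the terms with $\epsilon$ into the left side and integrate over $\varpi(dx)$. This gives

$$\mathbf E\big[(\chi\Lambda)(x+it)^2\big]\lesssim(Nt)^{-2}+\mathbf E\min(\Theta_q,\Theta_q^2),\qquad q\in\{\tfrac32,2\}.\tag{5.9}$$

**Step 3: closing the estimate.** On $\Omega(x)$, let $t_*\in[s,t_0]$ be the largest $t$ with $\Lambda(x+it)\ge\varepsilon_0$. By the last bound in (5.6), there is $c>0$ such that $\varepsilon_0/2\le\Lambda\le\varepsilon_0$ for $t\in[t_*,(1+c)t_*]$. This interval lies in $[s,t_0]$.

Next, $|m_N'(x+it)|\le t^{-1}\operatorname{Im}m_N$, so $|\partial_t\log|m_N||\le1/t$. As $|m_N|\lesssim1$ for $t\ge t_*$, it follows that $M(x)\lesssim t_*/s$. Together these facts give

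$$\m\mathbf 1_{\Omega(x)}M(x)\lesssim\frac1s\int_s^{t_0}(\chi\Lambda)(x+it)^2\,dt .$$

Now use (5.9) with $q=\frac32$. We have $\Theta_{3/2}=(y_0/y)^{2/3}$, where $y=t/s$ and $y_0=\bar MK^{-3/2}$. Also,

$$\int_0^\infty\min\big((y_0/y)^{2/3},(y_0/y)^{4/3}\big)\,dy=6y_0 .$$

By the symmetry between $x$ and $x'$, we have $\mathbf E\bar M=2\mathbf EM(x)$. Hence

$$\mathbf E\big[\mathbf 1_{\Omega(x)}M(x)\big]\lesssim K^{-2}+K^{-3/2}\,\mathbf EM(x).$$

On the other hand, $\mathbf EM(x)\le C+\mathbf E[\mathbf 1_{\Omega(x)}M(x)]$, and $M\le1+1/s$ is bounded. For $K\ge K_0$ the first two claims follow. The third is (5.9) with $q=2$, because $\Theta_2^2\le K^{-2}\bar M$. ∎

*Proof of Lemma 4.2.* Take $c_1=c_2=0$ and $\varpi=\delta_x$, so that $\mathbf E=\mathbb E$. For fixed $s$, Proposition 5.2 gives $\mathbb E|m_N-m|\le C_s/N$ for $s\le t\le t_0$.

For $t\ge t_0$, (5.5) holds without a cutoff. In this range $\|G\|\le1/t$ and $\|\nabla\overline{S_j(e_n)}\|\lesssim\|e_n\|_\infty/(Nt)$. So (5.3) with $F=\overline{S_j(e_n)}$ gives

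$$\mathbb E\Lambda^2\lesssim N^{-2}t^{-1}+(Nt)^{-1}\,\mathbb E\Lambda .$$

By (5.1), $\mathbb E|m_N-m|\lesssim N^{-1}t^{-3/2}$ for $t\ge t_0$. Finally, $X$ vanishes at infinity. Integrate $X'=-N(m_N-m)$ down one vertical line and then along $I+it$. ∎

## 6. Proof of Proposition 4.1

### 6.1. The two-point kernel

For $z\in\mathbb C^+$ and $\zeta\in\mathbb C\setminus\mathbb R$ define

$$\mathcal K(z,\zeta)=-\frac1{m(z)}\sum_{i=1,2}\omega_i'(z)\,\tau\big([a_i,G(\zeta)]\,R_i(z)G(z)\big).$$

We extend $\Lambda$ and $\chi$ to the lower half-plane by reflection. As before, $K=Ns\ge K_0$.

**Lemma 6.1.** *Let $z\in\{z_1,z_2\}$. Let $\zeta$ be one of $z_l,\bar z_l,z_l',\bar z_l'$ with $l\in\{1,2\}$, and let $h\in\{1,g(Z)\}$. Then*

$$\mathbf E\big[h\,\chi(z)^2\,\mathcal K(z,\zeta)\big]=\mathbf 1_{\operatorname{Im}\zeta<0}\,\mathbf E\Big[\frac h{z-\zeta}\Big]+O\big(s^{-1}K^{-1/2}+1\big).$$

*Proof.* **Step 1: cutoffs.** Both $|\mathcal K(z,\zeta)|$ and $\mathbf 1_{\operatorname{Im}\zeta<0}|z-\zeta|^{-1}$ are $\lesssim s^{-1}(M(x)M(\operatorname{Re}\zeta))^{1/2}$. By Proposition 5.2 and the Cauchy–Schwarz inequality, the event $\Omega(x)\cup\Omega(\operatorname{Re}\zeta)$ contributes $O(s^{-1}K^{-3/4})$. So it suffices to prove the estimate with the cutoff $\hat\chi=\chi(z)\chi(\zeta)$ in both expectations.

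Fix $x,x'$ and put

$$W=h\,\psi(Z)Z^{-2}e^{\ell_s(x)+\ell_s(x')},\qquad\mathcal E=\mathbb E\Big[W\big(K^{-1}+s+(\chi\Lambda)(z)+(\chi\Lambda)(\zeta)\big)\Big].$$

We will show that

$$s\,\mathbb E[W\hat\chi\,\mathcal K(z,\zeta)]=\mathbf 1_{\operatorname{Im}\zeta<0}\,\frac s{z-\zeta}\,\mathbb E[W\hat\chi]+O(\mathcal E).\tag{6.1}$$

The lemma then follows on integrating against $\varpi(dx)\varpi(dx')/\mathbb E\psi(Z)$. Indeed, by Proposition 5.2, the integral of $\mathcal E$ is $O(K^{-1}+s)$.

For $J\in\{1,R_1(z),R_2(z)\}$ and a matrix $T$, let

$$\mathcal L_J(T)=s\,\mathbb E\big[W\hat\chi\,\tau(T\,G(\zeta)\,J\,G(z))\big].$$

Since $[a_i,G(\zeta)]=[a_i-\omega_i(z),G(\zeta)]$, we have

$$s\,\mathbb E\big[W\hat\chi\,\tau([a_i,G(\zeta)]R_i(z)G(z))\big]=\mathcal L_{R_i(z)}(a_i-\omega_i(z))-\mathcal L_1(1).\tag{6.2}$$

**Step 2: a Ward identity with two resolvents.** Write $\mathsf Y=G(\zeta)JG(z)$ and $f=f(a_j)$, where $\|f\|_{\mathcal H}\lesssim1$. Apply (3.5) with $w=f\mathsf Y$ and $F=sW\hat\chi$. The sum on its left side is

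$$\tau(f\mathsf Y)\big(1-\tau(a_jG(z))\big)+\tau(a_jf\mathsf Y)\,m_N(z)-\tau(fG(\zeta))\,\tau(a_j\mathsf Y)+\big(\tau(a_jfG(\zeta))-\tau(f)\big)\tau(\mathsf Y).\tag{6.3}$$

If $J=R_j(z)$, there are also the terms $\tau(fG(\zeta))\tau(JG(z))-\tau(fG(\zeta)J)\,m_N(z)$. By (5.1), they are $O(1)$ on the support of $\hat\chi$, so they contribute $O(\mathcal E)$.

On this support, (5.6) gives $\|\mathsf Y\|_1\lesssim s^{-1}$ and $\|\nabla\hat\chi\|\lesssim N^{-1}s^{-2}$. Also $\|\nabla\log W\|\lesssim s^{-1}$. Each trace $\tau(P_l(P_l')^T)$ contains at most three resolvents and is $O(s^{-2})$. Hence the right side of (3.5) is $O(K^{-1}\mathbb EW)$.

In (6.3), replace each trace containing a single resolvent by its deterministic value from (5.1). Since $s\|\mathsf Y\|_1\lesssim1$, this costs $O(\mathcal E)$. We obtain

$$m(z)\,\mathcal L_J\big((a_j-\omega_j(z))f\big)=\tau(fR_j(\zeta))\,\mathcal L_J(a_j-\omega_j(\zeta))+O(\mathcal E).$$

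Put $y_j=\mathcal L_J(a_j-\omega_j(\zeta))/m(z)$. The choices $f=R_j(z)$ and $f=1$ give

$$\mathcal L_J(1)=L_j(z,\zeta)\,y_j+O(\mathcal E),\qquad\mathcal L_J(a_j-\omega_j(z))=m(\zeta)\,y_j+O(\mathcal E).\tag{6.4}$$

**Step 3: the case $\operatorname{Im}\zeta>0$.** By (2.1),

$$m(z)(y_1+y_2)=\mathcal L_J(H-\zeta)+\frac{\mathcal L_J(1)}{m(\zeta)} .$$

Here $\mathcal L_J(H-\zeta)=s\,\mathbb E[W\hat\chi\,\tau(JG(z))]=O(\mathcal E)$. Together with (6.4), this shows that the image of $(y_1,y_2)$ under the map (3.2) is $O(\mathcal E)$. By (3.3), $y_1$ and $y_2$ are $O(\mathcal E)$. So, by (6.4), both terms on the right of (6.2) are $O(\mathcal E)$. This proves (6.1) in this case.

**Step 4: the case $\operatorname{Im}\zeta<0$.** Now $|m(z)-m(\zeta)|\gtrsim1$, so $|L_j(z,\zeta)|\gtrsim1$ by (3.1). Also $|z-\zeta|\ge2s$. Put $\sigma=s\,\mathbb E[W\hat\chi]/(z-\zeta)$. The identity $G(z)-G(\zeta)=(z-\zeta)G(z)G(\zeta)$ and (5.1) give

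$$\mathcal L_1(1)=\sigma\big(m(z)-m(\zeta)\big)+O(\mathcal E),\qquad\mathcal L_{R_i(z)}(1)=\sigma\big(L_i(z,z)-L_i(z,\zeta)\big)+O(\mathcal E).$$

Eliminating $y_i$ from (6.4), we find that (6.2) equals

$$\sigma\Big(m(\zeta)\frac{L_i(z,z)}{L_i(z,\zeta)}-m(z)\Big)+O(\mathcal E).$$

By (3.1) and (2.1),

$$\frac1{L_1(z,\zeta)}+\frac1{L_2(z,\zeta)}=\frac{z-\zeta}{m(z)-m(\zeta)}+\frac1{m(z)m(\zeta)} .$$

Using (3.1) once more,

$$\sum_i\omega_i'(z)\Big(m(\zeta)\frac{L_i(z,z)}{L_i(z,\zeta)}-m(z)\Big)=-m(z)+(z-\zeta)\,\frac{m'(z)m(\zeta)}{m(z)-m(\zeta)} .$$

The last fraction is bounded, and $\sigma(z-\zeta)=O(\mathcal E)$. Multiplying by $-\sigma/m(z)$ gives (6.1). ∎

### 6.2. Completion of the proof

Let $z\in\{z_1,z_2\}$ and $\chi=\chi(z)$. By Proposition 5.2,

$$\mathbf E[N(m_N-m)]=\mathbf E[N\chi^2(m_N-m)]+O(NK^{-3/2}),$$

and $NK^{-3/2}=s^{-1}K^{-1/2}$.

Take $f_j=\alpha_j/r$, so that $f_j(a_j)=R_j(z)$. By (5.4),

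$$Q_j(f_j)=m\,(m_N-m)-L_j(z,z)\,u_j(1)+O(\Lambda^2).$$

Multiply by $\omega_j'$, sum over $j$, and use (3.1) and (5.2). This gives

$$m_N-m=\frac1m\sum_j\omega_j'\,Q_j(f_j)+O(\Lambda^2).$$

The remainder contributes $N\,\mathbf E[\chi^2\Lambda^2]\lesssim s^{-1}K^{-1}$.

For the main term, apply (5.3) with $F=W_x\chi^2$ and integrate over $\varpi(dx)$. When $\nabla_j$ acts on $\chi^2$, the contribution is $O(s^{-1}K^{-1})$ by (5.6). When it acts on $W_x$, we use (5.7). Altogether,

$$\begin{aligned}\mathbf E[N\chi^2(m_N-m)]={}&\frac1\beta\sum_l\mathbf E\Big[\chi^2\big(c_l\mathcal K(z,z_l)+\bar c_l\mathcal K(z,\bar z_l)\big)\Big]\\&-\frac2\beta\sum_l\mathbf E\Big[g(Z)\chi^2\big(c_l\mathcal K(z,z_l')+\bar c_l\mathcal K(z,\bar z_l')\big)\Big]\\&-\vartheta\,\mathbf E\big[\chi^2\mathcal K(z,z)\big]+O(s^{-1}K^{-1}).\end{aligned}$$

Applying Lemma 6.1 to each term proves Proposition 4.1. ∎

## 7. Proof of the corollaries

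### 7.1. Proof of Corollary 2.4

Apply Theorem 2.3 on a slightly larger interval. With probability tending to one, $|X_+|\le\log^2N$ there. Then $|\lambda_k-\hat\lambda_k|\lesssim N^{-1}\log^2N$ whenever $\hat\lambda_k\in I$. Since $\rho$ is Lipschitz,

$$-d_k=\pi\big(k-N\mu((-\infty,\lambda_k])\big)+o(1).$$

Up to $o(1)$, this lies between $X_+(\lambda_k-)$ and $X_+(\lambda_k)$. Conversely, let $x$ lie in a slightly smaller interval, and let $k=\#\{i:\lambda_i\le x\}$. Then $\hat\lambda_k,\hat\lambda_{k+1}\in I$, and

$$-d_k\ge X_+(x)-o(1),\qquad d_{k+1}\ge X_-(x)-\pi-o(1).$$

So the first claim follows from Theorem 2.3.

For the second claim, put $\sigma_N^2=\beta^{-1}\log N$. The events $\{\lambda_k\le x\}$ and $\{\#\{i:\lambda_i\le x\}\ge k\}$ coincide. It is therefore enough to show that $X_+(x_N)/\sigma_N$ converges in law to a standard Gaussian $\mathcal G$, for any sequence $x_N$ in an interval as in Section 3.1.

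Fix a sign, and take $c_1,c_2$ from Lemma 4.4. Fix $K\ge K_0$, $s\le s_0$ and $y'<y$. Let $\eta=K/N$ and $\varpi=e^{-y'\sigma_N}\delta_{x_N}$. By (2.2), $Y_s(x_N)$ has variance $\sigma_N^2+O_{K,s}(1)$. By Lemma 4.2, $\ell_s(x_N)$ is tight. Hence $\Pi_s\to\mathbb P(\mathcal G>y')$. By Lemma 4.4 and Proposition 2.2,

$$\limsup_N\mathbb P\big(X_\pm(x_N)>y\sigma_N\big)\le\limsup_N\Pi_\eta\le\mathbb P(\mathcal G>y')+C(K^{-1/2}+s).$$

Let $K\to\infty$, $s\to0$ and $y'\uparrow y$. Since $X_-=-X_+$, the two signs together give the claim. ∎

### 7.2. Proof of Corollary 2.5

A GOE or GUE matrix is the sum of two independent copies of itself, each divided by $\sqrt2$. Conditionally on the eigenvalues of these summands, it has the spectrum of a free sum. Realize all dimensions on one probability space. Almost surely, Assumption 2.1 holds for large $N$, with semicircular limits and $\mathcal B=(-2,2)$. So our conclusions about $X_0$ and $X_\pm$ hold conditionally. By Fatou's lemma and dominated convergence they hold unconditionally, with the random centering $\mu=\mu_A\boxplus\mu_B$.

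It remains to show that replacing $\mu$ by the semicircle law changes $X$ by $O_{\mathbb P}(1)$, uniformly on $I+i(0,1]$. We have

$$\int\log(t-z)\,d\mu=\int\log(t-\omega_1)\,d\mu_A+\int\log(t-\omega_2)\,d\mu_B-\log(z-\omega_1-\omega_2).\tag{7.1}$$

Indeed, by (2.1) both sides have derivative $-m$, and their difference vanishes at infinity.

By the global central limit theorem [20], $N\int\log(t-\omega)\,d(\mu_A-\mu_1^\infty)(t)$ is $O_{\mathbb P}(1)$, locally uniformly in $\omega\in\mathbb C^+$. The same holds for its derivative and for $\mu_B$. So (2.1) is an $O_{\mathbb P}(1/N)$ perturbation of the limiting subordination equations. By Lemma 3.1, the solutions converge uniformly to the limiting ones and the Jacobian is bounded away from zero. The solutions therefore differ by $O_{\mathbb P}(1/N)$. Inserting this in (7.1) proves the claim. The statements about individual eigenvalues now follow as in Section 7.1. ∎

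## References

[1] L.-P. Arguin, D. Belius, P. Bourgade, Maximum of the characteristic polynomial of random unitary matrices, *Comm. Math. Phys.* 349 (2017).

[2] F. Augeri, O. Zeitouni, Maximum of the characteristic polynomial of random Jacobi matrices, preprint (2025).

[3] Z. Bao, L. Erdős, K. Schnelli, Local stability of the free additive convolution, *J. Funct. Anal.* 271 (2016).

[4] Z. Bao, L. Erdős, K. Schnelli, Local law of addition of random matrices on optimal scale, *Comm. Math. Phys.* 349 (2017).

[5] Z. Bao, L. Erdős, K. Schnelli, Convergence rate for spectral distribution of addition of random matrices, *Adv. Math.* 319 (2017).

[6] Z. Bao, K. Schnelli, Y. Xu, Central limit theorem for mesoscopic eigenvalue statistics of the free sum of matrices, *Int. Math. Res. Not.* (2022).

[7] S. Belinschi, H. Bercovici, A new approach to subordination results in free probability, *J. Anal. Math.* 101 (2007).

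[8] P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

[9] P. Bourgade, P. Lopatto, O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, *Geom. Funct. Anal.* 35 (2025).

[10] P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for β-ensembles, *Comm. Math. Phys.* 390 (2022).

[11] Z. Che, B. Landon, Local spectral statistics of the addition of random matrices, *Probab. Theory Related Fields* 175 (2019).

[12] R. Chhaibi, T. Madaule, J. Najnudel, On the maximum of the CβE field, *Duke Math. J.* 167 (2018).

[13] T. Claeys, B. Fahs, G. Lambert, C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate?, *Duke Math. J.* 170 (2021).

[14] B. Collins, J. Mingo, P. Śniady, R. Speicher, Second order freeness and fluctuations of random matrices III, *Doc. Math.* 12 (2007).

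[15] B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, *Ann. Probab.* 42 (2014).

[16] Y. Fyodorov, G. Hiary, J. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, *Phys. Rev. Lett.* 108 (2012).

[17] Y. Fyodorov, N. Simm, On the distribution of the maximum value of the characteristic polynomial of GUE random matrices, *Nonlinearity* 29 (2016).

[18] A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

[19] J. Gustavsson, Gaussian fluctuations of eigenvalues in the GUE, *Ann. Inst. H. Poincaré Probab. Statist.* 41 (2005).

[20] K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, *Duke Math. J.* 91 (1998).

[21] J.-P. Kahane, Sur le chaos multiplicatif, *Ann. Sci. Math. Québec* 9 (1985).

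[22] G. Lambert, E. Paquette, The law of large numbers for the maximum of almost Gaussian log-correlated fields coming from random matrices, *Probab. Theory Related Fields* 173 (2019).

[23] B. Landon, P. Sosoe, Applications of mesoscopic CLTs in random matrix theory, *Ann. Appl. Probab.* 30 (2020).

[24] T. Madaule, R. Rhodes, V. Vargas, Glassy phase and freezing of log-correlated Gaussian potentials, *Ann. Appl. Probab.* 26 (2016).

[25] E. Paquette, O. Zeitouni, The maximum of the CUE field, *Int. Math. Res. Not.* (2018).

[26] E. Paquette, O. Zeitouni, The extremal landscape for the CβE ensemble, arXiv:2209.06743.

[27] L. Pastur, M. Shcherbina, *Eigenvalue Distribution of Large Random Matrices*, Amer. Math. Soc., 2011.

[28] D. Voiculescu, Limit laws for random matrices and free products, *Invent. Math.* 104 (1991).
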